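\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{PROBLEM}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\esup}{\operatorname*{ess\,sup}}

\begin{document}

\title[Energy minimizers in injective spaces]{Lipschitz regularity of energy minimizers in injective metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimizers of the Reshetnyak energy from a planar domain to an injective metric space are locally Lipschitz, with a universal estimate. Hence canonically parametrized solutions of the absolute Plateau problem for the inscribed Riemannian area are locally Lipschitz. We also show that the optimal systolic ratio of a closed orientable surface of positive genus is attained by a metric whose conformal factor is bounded and lies in $W^{1,2}$.
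\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Lytchak and Wenger solved the Plateau problem in proper metric spaces in \cite{LW1}. In \cite{LW2} they showed that a solution for the inscribed Riemannian area $\mu^i$ is obtained by minimizing the Reshetnyak energy $E^2_+$. If the space has a quadratic isoperimetric inequality with constant $C$, such a solution is locally H\"older continuous with exponent $\frac1{4\pi C}$, and cones show that this is sharp. Lipschitz continuity is known under upper curvature bounds, by work going back to \cite{KS}. In \cite{LW3}, Section 11, Lytchak and Wenger ask which other conditions imply it, and whether solutions of the \emph{absolute} Plateau problem are Lipschitz.

In the absolute problem one minimizes area over all discs in all spaces containing a given metric circle. For $\mu^i$ this is Gromov's filling area problem for discs, see \cite{Gro}, \cite{Iva}. Its natural targets are the \emph{injective} spaces: the spaces $X$ such that every $1$-Lipschitz map from a subset of a metric space to $X$ has a $1$-Lipschitz extension. The model is $\ell^\infty$. Here there is no curvature bound, and the energy integrand is neither smooth nor strictly convex. The isoperimetric constant is $\frac1{2\pi}$, so \cite{LW2} gives the exponent $\frac12$. We show that the true exponent is $1$.

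\subsection{Energy minimizers}
Let $\Omega\subset\C$ be open. For $u\in W^{1,2}(\Omega,X)$ let $g_u$ be the generalized gradient, so that $E^2_+(u)=\int g_u^2$. We call $u$ a \emph{local minimizer} if $E^2_+(u)\le E^2_+(v)$ whenever $v=u$ outside a disc compactly contained in $\Omega$.

\begin{thm}\label{main}
Let $X$ be an injective metric space and let $u\in W^{1,2}(\Omega,X)$ be a local minimizer. Then $u$ has a locally Lipschitz representative, and $g_u\in W^{1,2}_{loc}(\Omega)$. There is a universal constant $C$ such that, for $\bar B_{3r}(x)\subset\Omega$,
$$\esup_{B_r(x)}g_u^2+\int_{B_{2r}(x)}|\nabla g_u|^2\le\frac C{r^2}\int_{B_{3r}(x)}g_u^2 .$$
\end{thm}

Let $D$ be the open unit disc. For a Jordan curve $\Gamma\subset X$, let $\Lambda(\Gamma,X)$ be the set of maps in $W^{1,2}(D,X)$ whose trace is a weakly monotone parametrization of $\Gamma$. As in \cite{LW2}, a map in $\Lambda(\Gamma,X)$ is \emph{$\mu^i$-minimal} if it has least $\mu^i$-area, and least energy among the maps of least area. It \emph{solves the absolute Plateau problem} if its area is least among all discs in all complete spaces containing $\Gamma$ isometrically. For $\Gamma$ of finite length, $\mu^i$-minimal solutions of the absolute problem exist by \cite{LW1}.

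\begin{cor}\label{plateau}
Let $u\in\Lambda(\Gamma,X)$ be $\mu^i$-minimal. If $X$ is injective, or if $u$ solves the absolute Plateau problem, then $u$ is locally Lipschitz on $D$.
\end{cor}

This answers the question from \cite{LW3} for the area $\mu^i$ and in the interior of the disc. For comparison, Lytchak and Stadler \cite{LS} have recently constructed Lipschitz least-area discs in Euclidean space by means of Alexandrov geometry. In the opposite direction, Guerra and Tione \cite{GT} have shown that planar minimizers of smooth strongly polyconvex energies need not be $C^1$.

\subsection{Extremal metrics}
Let $M$ be a closed Riemann surface of positive genus with a smooth conformal background metric. Assign a number $\ell(c)\ge0$ to each non-trivial free homotopy class of loops $c$. A Borel function $\rho:M\to[0,\infty]$ is \emph{admissible} if $\int_c\rho\ge\ell(c)$ for every non-contractible Lipschitz loop $c$. Its area is $\int_M\rho^2$.

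\begin{thm}\label{extremal}
If there is an admissible function of finite area, then there is one of least area. It is unique up to null sets, and it can be chosen to be bounded and in $W^{1,2}(M)$.
\end{thm}

\begin{cor}\label{systole}
On a closed orientable surface of positive genus, consider the infimum of the areas of Riemannian metrics in which all non-contractible loops have length at least $1$. This infimum is attained by a metric $\rho^2g_0$, where $g_0$ is smooth and $\rho\in L^\infty\cap W^{1,2}$.
\end{cor}

If the shortest loops do not cross, extremal metrics are given by quadratic differentials \cite{Str}. In the systolic problem they do cross. Gromov obtained extremal objects as limits of metrics (\cite{Gro}, Section 5.6). Calabi \cite{Cal} and Bryant \cite{Bry} studied their local structure under smoothness assumptions, and related problems from string theory have been studied numerically \cite{HZ}. We know of no earlier general regularity result beyond $\rho\in L^2$.

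Our method leaves the following questions open.

\begin{quest}
Is the function $\rho$ in Corollary \ref{systole} continuous? Does Corollary \ref{plateau} hold for the Hausdorff and Holmes--Thompson areas?
\end{quest}

\subsection{Comments on the proof}
All results follow from an estimate for maps into $\ell^\infty_m$ which does not depend on $m$, Theorem \ref{finite}. A minimizer into $\ell^\infty_m$ defines $m$ weighted families of geodesics of the metric $g^2|dz|^2$, where $g=g_u$. We encode their directions at $x$ in a finite Blaschke product $\varphi(x,\cdot)$, which turns out to be a first integral of the complexified geodesic equation.

We then solve the complex eikonal equation $\partial S\,\db S=\tau g^2$, starting at $\tau=0$. The solution can only break down when its Beltrami coefficient $\zeta=\db S/\partial S$ reaches the unit circle. The maximum principle for $\varphi(x,\zeta(x))$ prevents this for $|\tau|\le R_0$, with $R_0$ independent of $m$. Since $\zeta=\tau g^2+O(\tau^2)$, the Schwarz lemma gives $g^2\le1/R_0$.

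Several ingredients have precedents. The domain variations in Lemma \ref{cacc} are in the spirit of \cite{KS}. For smooth metrics, the moment equations \eqref{moments} go back to \cite{GK}, and their holomorphic form is related to \cite{PU} and to the transport twistor space of \cite{BP}. Loewner flows like the one in Lemma \ref{lower} appear for the Benney hierarchy in \cite{GTs}. The complex eikonal equation was studied in \cite{MT}.

\section{Preliminaries}

\subsection{Notation}
We write $B_r(x)$ for open discs in $\C=\R^2$, and $B_r=B_r(0)$. Means are denoted by $\fint$, and $\partial,\db$ are the Wirtinger derivatives in the space variable. By $\omega_\eps$ we denote a standard radial mollifier supported in $B_\eps$. For $|\zeta|<1$ we set
$$L_\pm=\db\pm\zeta\partial .$$
The operator $L_+$ becomes $\db$ after a real linear change of variables. In particular, if $w$ and $L_+w$ are in $L^2_{loc}$, then $w\in W^{1,2}_{loc}$. For Sobolev maps into metric spaces we refer to \cite{LW1}, \cite{HKST}.

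\subsection{Beltrami equations}\label{beltrami}
We use the following facts, see \cite{AIM}, \cite{LV}.

The Cauchy transform $\mathcal C$ inverts $\db$. The Beurling transform $\mathcal B=\partial\mathcal C$ is an isometry of $L^2(\C)$, and its norm on $L^p$ tends to $1$ as $p\to2$.

Let $w\in W^{1,2}_{loc}$ solve $\db w=\nu\,\partial w$, where $|\nu|\le k<1$. Then $w$ is a holomorphic function of a quasiconformal homeomorphism. Hence it satisfies the maximum principle. If it is bounded, its isolated singularities are removable, and it is locally H\"older continuous with constants depending only on $k$ and $\sup|w|$.

If moreover $w=z+\mathcal Ch$ with $h\in L^2$ of compact support, then $w$ is a homeomorphism of $\C$. If in addition $|\nu(z)|\,|z-x|^{-2}$ is integrable near $x$, then $w$ has a non-zero complex derivative at $x$. This is the Teichm\"uller--Wittich--Belinskii theorem (\cite{LV}, Chapter V).

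\subsection{Blaschke products}
For $m\ge1$ and $0\le t<1$ put
$$\kappa(t)=\tanh(2m\artanh t^{1/m})\in[t,1).$$

\begin{lem}\label{blaschke}
Let $\varphi$ be a Blaschke product of degree at most $m$. Any connected subset of $D$ which contains $0$, and on which $|\varphi|\le t$, lies in $\{|\zeta|\le\kappa(t)\}$.
\end{lem}

\begin{proof}
The number $|\varphi(\zeta)|$ is the product of the pseudo-hyperbolic distances from $\zeta$ to the zeros. So the set is covered by $m$ hyperbolic discs of radius $\artanh t^{1/m}$. Being connected, it has diameter at most $2m\artanh t^{1/m}$.
\end{proof}

\section{Minimizers with finitely many components}

Throughout this section and the next, $u=(u_1,\dots,u_m)\in W^{1,2}(B_3,\R^m)$ minimizes $\int g^2$ for its own boundary values, where $g=\max_i|\nabla u_i|$. We assume $g\not\equiv0$. Our aim is the following result.

\begin{thm}\label{finite}
There is a constant $C$, independent of $m$, such that
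$$\esup_{B_1}g^2+\int_{B_2}|\nabla g|^2\le C\int_{B_3}g^2 .$$
\end{thm}

\subsection{Sobolev regularity of $g$}
Put $p_i=\nabla u_i$. The functional is convex and continuous on $W^{1,2}$. By the chain rule for subdifferentials \cite{ET}, there are measurable functions $\lambda_i\ge0$ with
\begin{equation}\label{EL}
\sum_i\lambda_i=1,\qquad |p_i|=g\ \text{ on }\{\lambda_i>0\},\qquad \dv(\lambda_ip_i)=0 .
\end{equation}
For $h\in\R^2$ set
$$d_i^h(x)=g(x+h)^2-|p_i(x+h)|^2+|p_i(x+h)-p_i(x)|^2 .$$
Then $d_i^h\ge|p_i(\cdot+h)-p_i|^2$, and on $\{\lambda_i>0\}$ we have
\begin{equation}\label{polar}
2\langle p_i,\,p_i(\cdot+h)-p_i\rangle=g(\cdot+h)^2-g^2-d_i^h .
\end{equation}

\begin{lem}\label{cacc}
On compact subsets of $B_3$ we have $\int\lambda_id_i^h=O(|h|^2)$. Moreover, $g\in W^{1,2}_{loc}$. For all Lipschitz functions $\eta$ with compact support, and with a universal constant $C$,
\begin{equation}\label{cacceq}
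\int\eta^2|\nabla g|^2\le C\int g^2|\nabla\eta|^2 .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\eta$ is smooth. For small $h$, let the index $\pm$ denote composition with the diffeomorphism $x\mapsto x\pm\eta(x)h$, and let $d_i^\pm(x)=d_i^{\pm\eta(x)h}(x)$. Test \eqref{EL} with $u_i^++u_i^--2u_i$ and use \eqref{polar}. This gives
$$\sum_i\int\lambda_i(d_i^++d_i^-)=\int(g_+^2+g_-^2-2g^2)+2\sum_i\int\lambda_i\langle p_i,\nabla\eta\rangle\langle h,p_i^+-p_i^-\rangle .$$
The last term is at most half of the left side plus $4|h|^2\int g^2|\nabla\eta|^2$. By a change of variables, the first term on the right equals $\int g^2\,\partial_h^2(\eta^2)+O(|h|^3)$. Hence
\begin{equation}\label{second}
\sum_i\int\lambda_i(d_i^++d_i^-)\le\int g^2\big(2\partial_h^2(\eta^2)+8|h|^2|\nabla\eta|^2\big)+O(|h|^3).
\end{equation}
Taking $\eta=1$ on a given compact set proves the first claim.

On $\{\lambda_i>0\}$ we have $g-g_\pm\le|p_i^\pm-p_i|$. Therefore
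$$\max(g-g_\pm,0)^2\le\sum_i\lambda_id_i^\pm .$$
Thus the difference quotients of $g$ are bounded in $L^2_{loc}$, and $g\in W^{1,2}_{loc}$. Now put $h=te$ with $|e|=1$, divide \eqref{second} by $t^2$, let $t\to0$ and integrate by parts. We obtain
$$\int\eta^2(\partial_eg)^2\le-8\int g\eta\,\partial_eg\,\partial_e\eta+8\int g^2|\nabla\eta|^2,$$
which implies \eqref{cacceq}.
\end{proof}

\subsection{A holomorphic first integral}
Write $p_i=ge^{i\theta_i}$ where $\lambda_ig>0$, and put $\theta_i=0$ elsewhere. Define the moments
$$c_l=\sum_j\lambda_je^{-2il\theta_j},\qquad l\ge0 .$$

\begin{lem}
For all $l\ge1$ we have, in the sense of distributions,
\begin{equation}\label{moments}
\db(gc_l)+\partial(gc_{l-1})=(2l-1)(c_{l-1}\,\partial g-c_l\,\db g).
\end{equation}
\end{lem}

\begin{proof}
Fix $j$ and drop it from the notation. Let $\chi$ be a smooth function on $\R^2$ which is bounded together with its gradient, and let $p_\eps=p*\omega_\eps$. The matrix $\nabla p_\eps$ is symmetric, so \eqref{EL} gives
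$$\dv(\lambda p\,\chi(p_\eps))=\lambda\langle\nabla\chi(p_\eps),V_\eps\rangle,$$
where
$$V_\eps(x)=-\int\langle p(x),p(x+h)-p(x)\rangle\nabla\omega_\eps(h)\,dh .$$
By \eqref{polar},
$$\lambda V_\eps=\frac\lambda2\,\nabla(g^2*\omega_\eps)+\frac\lambda2\int d^h\,\nabla\omega_\eps(h)\,dh .$$
The last term is $O(\eps)$ in $L^1_{loc}$ by Lemma \ref{cacc}. In the limit,
$$\dv(\lambda p\,\chi(p))=\lambda g\langle\nabla\chi(p),\nabla g\rangle .$$
Cutting off near $p=0$ and using dominated convergence, we extend this to functions $\chi=\chi(\theta)$ of the angle. Recall here that $\nabla g=0$ almost everywhere on $\{g=0\}$. In complex notation the identity reads
$$\partial(\lambda ge^{i\theta}\chi)+\db(\lambda ge^{-i\theta}\chi)=i\lambda\chi'(\theta)\,(e^{i\theta}\partial g-e^{-i\theta}\db g).$$
Take $\chi=e^{-i(2l-1)\theta}$ and sum over $j$.
\end{proof}

For $|\zeta|<1$ we define
$$G(x,\zeta)=\sum_{l\ge1}c_l(x)\zeta^l,\qquad\varphi=\frac G{1+G},\qquad\psi=g\varphi .$$
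The function $1+G=\sum_j\lambda_j(1-\zeta e^{-2i\theta_j})^{-1}$ has real part greater than $\frac12$ in $D$. Its real part equals $\frac12$ on the unit circle away from the poles. Therefore \emph{$\varphi(x,\cdot)$ is a Blaschke product of degree at most $m$ with $\varphi(x,0)=0$}. In particular $|\varphi|\le|\zeta|$.

Multiplying \eqref{moments} by $\zeta^l$ and summing, we get
\begin{equation}\label{Geq}
L_+(gG)=G\,L_+g-2\zeta G_\zeta\,L_-g .
\end{equation}
Hence $gG\in W^{1,2}_{loc}$, locally uniformly in $\zeta$. Now $\psi$ is a Lipschitz function of the pair $(g,gG)$, which is smooth where $g>0$. So $\psi\in W^{1,2}_{loc}$, and the chain rule gives
\begin{equation}\label{psieq}
L_+\psi=\varphi\,L_+g-2\zeta\varphi_\zeta\,L_-g .
\end{equation}
Where $g$ is locally bounded away from $0$, this says that
\begin{equation}\label{phieq}
L_+\varphi+2\zeta\,\frac{L_-g}g\,\varphi_\zeta=0 .
\end{equation}

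Let $n\ge1$ be the least index with $gc_n\not\equiv0$. It exists because $\varphi(x,\cdot)\not\equiv0$. Equation \eqref{moments} then reads $\db(gc_n)=-(2n-1)c_n\db g$. It follows that
\begin{equation}\label{Psi}
\Psi=g^{2n}c_n\ \text{ is holomorphic},\qquad\Psi\not\equiv0,\qquad|\Psi|\le g^{2n}.
\end{equation}

Next we show that averaging destroys \eqref{psieq} only to second order. Fix $r<1$, put $r_1=\frac{1+r}2$, and define
$$e(U)^2=\int_U\Big(|\nabla g|^2+\int_{|\zeta|=r_1}|\nabla\psi|^2\,|d\zeta|\Big)dx .$$
Let $U$ be a disc $B_s(y)$ or an annulus $B_s(y)\setminus B_{s/2}(y)$. Consider an averaging operator $Nw=\int_Uw(x)\,\mathfrak n(x,\zeta)\,dx$. We assume that its kernel is holomorphic in $\zeta$ for $|\zeta|\le r_1$, has integral $1$, and satisfies $|\mathfrak n|\le Ks^{-2}$.

\begin{lem}\label{average}
For $c>0$ there are $\delta,C>0$, depending only on $c,r,K$, with the following property. Let $\fint_Ug\ge c$ and $e=e(U)\le\delta$. Then $|Ng|\ge c/2$. On $\{|\zeta|\le r\}$, the holomorphic function $\tilde\varphi=N\psi/Ng$ is within $Ce$ of one of the Blaschke products $\varphi(x,\cdot)$, and
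$$\int_U\big|L_+\psi-\tilde\varphi\,L_+g+2\zeta\tilde\varphi_\zeta\,L_-g\big|\,dx\le Cse^2 .$$
\end{lem}

\begin{proof}
Let $\bar g,\bar\psi$ be the means over $U$, so that $|\bar\psi|\le\bar g$. By the Poincar\'e inequality, $g-\bar g$ and $\psi-\bar\psi$ are $O(e)$ in mean square on $U\times\{|\zeta|=r_1\}$. The same then holds for $Ng-\bar g$, for $N\psi-\bar\psi$, and for $\bar g\varphi-\bar\psi$, since $|\varphi|\le1$. The first of these is even $O(e)$ uniformly for $|\zeta|\le r_1$. Hence $\varphi-\tilde\varphi=O(e)$ in mean square, and Cauchy's formula gives
$$\fint_U\ \sup_{|\zeta|\le r}\big(|\varphi-\tilde\varphi|+|\varphi_\zeta-\tilde\varphi_\zeta|\big)^2\le Ce^2 .$$
By \eqref{psieq}, the integrand in the statement is
$$|(\varphi-\tilde\varphi)L_+g-2\zeta(\varphi_\zeta-\tilde\varphi_\zeta)L_-g| .$$
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The zeros of $g$}
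The constants in this subsection may depend on $m$.

\begin{lem}\label{lower}
There is $\eps_0>0$ such that the following holds. If $B=B_t(x)$ is compactly contained in $B_3$ and $\|\nabla g\|_{L^2(B)}<\eps_0\fint_Bg$, then $g$ is bounded away from $0$ near $x$.
\end{lem}

\begin{proof}
After translating and rescaling, $B=B_1$ and $\fint_Bg=1$. We use Lemma \ref{average} with $r=\frac14$. Fix $t_0>0$ with $\kappa(3t_0)<\frac14$, and let $\delta>0$ be small.

By \eqref{Geq}, on $B_1$ the function $gG$ is the sum of two terms. The first has gradient $O(\eps_0)$ in $L^2$. The second solves $L_+w=0$ and is bounded in $L^2$. Hence $e(B_\vartheta)\le C(\eps_0+\vartheta)$ for $\vartheta\le\frac12$. Choose $\vartheta$, and then $\eps_0$, so small that $e(B_\vartheta)\le\delta$ and $\|g-1\|_{L^2(B_1)}\le\delta\vartheta$.

Fix $y\in B_{\vartheta/2}$ and let $z$ be the coordinate centred at $y$. For $s\le s_0=\vartheta/2$ put $U_s=B_s(y)\setminus B_{s/2}(y)$ and $e_s=e(U_s)$. With $W=z-\zeta\bar z$, define
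$$N_sw=\frac1{2\pi i\log2}\int_{s/2}^s\frac{dt}t\oint_{|z|=t}w\,\frac{dW}W .$$
This is an averaging operator on $U_s$ as above. Since $L_+W=0$, Stokes' theorem gives
$$s\,\partial_sN_sw=\frac1{\pi\log2}\int_{U_s}\frac{L_+w}W .$$
Let $a_s$ be the value of $N_sg$ at $\zeta=0$. It is a mean of $g$ over $U_s$ with a positive weight, and $a_{s_0}\ge\frac12$.

Suppose that $a_s\ge\frac12\sqrt{t_0}$ on some interval $[s_1,s_0]$. On this interval, Lemma \ref{average} shows that $\varphi_s=N_s\psi/N_sg$ satisfies, for $|\zeta|\le\frac14$,
$$s\,\partial_s\varphi_s+\zeta v_s\,\partial_\zeta\varphi_s=O(e_s^2),\qquad v_s(\zeta)=\frac2{\pi\log2\cdot N_sg}\int_{U_s}\frac{L_-g}W .$$
Note that $v_s(0)=2s\,\partial_s\log a_s$.

Let $F_s$ be the flow of the equation $s\,\partial_s\zeta=\zeta v_s(\zeta)$, started at time $s_1$ on the disc $\Delta=\{|\zeta|\le t_0\}$. It is holomorphic and fixes $0$, and $F_s'(0)=(a_s/a_{s_1})^2$. We have $\int e_s^2\,ds/s\le\delta^2$. So, as long as $F_s(\Delta)$ stays in $\{|\zeta|\le\frac14\}$, we have $|\varphi_s|\le t_0+C\delta$ on $F_s(\Delta)$. If $\delta$ is small, some Blaschke product $\varphi(x',\cdot)$ therefore has modulus at most $3t_0$ on this connected set. By Lemma \ref{blaschke}, $F_s(\Delta)\subset\{|\zeta|\le\kappa(3t_0)\}$. Thus the flow exists up to time $s_0$. The Schwarz lemma gives $(a_{s_0}/a_{s_1})^2\le1/(4t_0)$, and hence $a_{s_1}\ge\sqrt{t_0}$.

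By continuity in $s_1$, we get $a_s\ge\sqrt{t_0}$ for all $s\le s_0$. So $g\ge\sqrt{t_0}$ at all Lebesgue points in $B_{\vartheta/2}$.
\end{proof}

\begin{cor}\label{zeros}
There is a closed discrete set $Z\subset B_3$ outside of which $g$ is locally bounded away from $0$. There is $\beta\in(0,\frac12]$ such that, for each $x\in Z$,
\begin{equation}\label{decay}
\fint_{B_t(x)}g^2+\int_{B_t(x)}|\nabla g|^2=O(t^{2\beta})\qquad\text{as }t\to0 .
\end{equation}
\end{cor}

\begin{proof}
Let $Z$ be the set of points near which $g$ is not bounded away from $0$. For $x\in Z$ put $E(t)=\int_{B_t(x)}|\nabla g|^2$. By Lemma \ref{lower} and the Poincar\'e inequality, $\fint_{B_t(x)}g^2\le CE(t)$ for all small $t$. Apply \eqref{cacceq} with a logarithmic cut-off between the radii $2^{-N}t$ and $t$. This gives
$$E(2^{-N}t)\le\frac C{N^2}\sum_{j=0}^{N-1}\fint_{B_{2^{-j}t}(x)}g^2\le\frac CN\,E(t).$$
Choosing $N\ge2C$ and iterating proves \eqref{decay}. By \eqref{Psi}, it follows that $\Psi(x)=0$. So $Z$ is discrete.
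\end{proof}

\section{The complex eikonal equation}

In this section we prove Theorem \ref{finite}. We normalize $\int_{B_3}g^2=1$. By \eqref{cacceq}, the integral $\int_{B_2}|\nabla g|^2$ is universally bounded, so it remains to bound $g$ on $B_1$. Put
$$k=\kappa(\tfrac34),\qquad k'=\frac{1+k}2 .$$
These numbers lie in $[\frac34,1)$ and depend on $m$.

\subsection{The truncated equation}
For $c,A\in\C$ let
$$H(c,A)=\frac{c\bar A}{\max(|A|^2,\,|c|/k')},\qquad H(0,A)=0 .$$
Thus $H=c/A$ if $0<|c|\le k'|A|^2$. The function $H$ is $k'$-Lipschitz in $A$ and satisfies $|H|\le\sqrt{|c|}$. The function $H(b^2,A)$ is Lipschitz in $b\in\C$ with a universal constant.

Let $\gamma\ge0$ be a function in $L^2(\C)$ with compact support, and let $\tau\in\C$. By the contraction principle there is a unique $h\in L^2(\C)$ with
$$h=H(\tau\gamma^2,A),\qquad A=1+\mathcal Bh .$$
We write $A=A[\gamma,\tau]$. The map $S=z+\mathcal Ch$ satisfies $\partial S=A$ and $\db S=h$. The properties of $H$ give
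\begin{equation}\label{L2}
\|A-1\|_2\le\sqrt{|\tau|}\,\|\gamma\|_2,\qquad
\|A[\gamma,\tau]-A[\tilde\gamma,\tilde\tau]\|_2\le\frac{C\,\|\sqrt\tau\gamma-\sqrt{\tilde\tau}\tilde\gamma\|_2}{1-k'} .
\end{equation}
Fix $p>2$ such that $k'\|\mathcal B\|_{L^q}<1$ for $q=p$ and for the conjugate exponent $q=p'$. The second estimate in \eqref{L2} also holds in $L^p$, with another constant. Apply these estimates to translates of $\gamma$. We see that $A-1\in W^{1,2}$ if $\gamma\in W^{1,2}$. If $\gamma$ is Lipschitz, then $A-1$ is bounded in $W^{1,p}$, locally uniformly in $\tau$. In this case $A$ is jointly continuous in $(x,\tau)$.

Let $\tau\ne0$ and $\gamma\in W^{1,2}$. Consider an open set on which $\gamma$ is bounded, bounded away from $0$, and satisfies $|\tau|\gamma^2\le k'|A|^2$. There $h=\tau\gamma^2/A$. From $\db A=\partial h$ we get $\db A+\zeta\,\partial A=2\zeta A\,\partial\gamma/\gamma$, where $\zeta=\tau\gamma^2/A^2$. Equivalently,
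\begin{equation}\label{char}
\db\zeta+\zeta\,\partial\zeta=2\zeta\,\frac{\db\gamma-\zeta\,\partial\gamma}\gamma .
\end{equation}
For $\gamma=g$ this is the characteristic equation of \eqref{phieq}.

\begin{lem}\label{epsreg}
For $\beta\in(0,\frac12]$ there is $\eps_1>0$, depending only on $\beta$, with the following property. Let $\gamma$ be Lipschitz and $A=A[\gamma,\tau]$. Suppose that for some $y$, $r$ and $a\ne0$,
$$\fint_{B_r(y)}|A-a|^2+|\tau|\Big(\fint_{B_r(y)}\gamma^2+\sup_{t\le r}\Big(\frac rt\Big)^{2\beta}\int_{B_t(y)}|\nabla\gamma|^2\Big)\le\eps_1^2|a|^2 .$$
Then $A(y)\ne0$ and $|\tau|\gamma(y)^2\le\frac14|A(y)|^2$.
\end{lem}

\begin{proof}
Since $H(c,A)/a=H(c/a^2,A/a)$, we may divide by $a$ and assume $a=1$. Put $b=\sqrt\tau\gamma$ and $b_0=b(y)$. By the Poincar\'e inequality, $|b_0|\le C\eps_1$, and the mean square norm of $b-b_0$ on $B_t(y)$ is at most $C\eps_1(t/r)^\beta$. Let $a_t$ be the mean of $A$ on $B_t(y)$, and let $X(t)$ be the mean square norm of $A-a_t$ there.

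Assume $|a_t|\ge\frac12$. Distinguishing the cases $|A|\ge\frac14$ and $|A|<\frac14$, we find
$$|H(b_0^2,A)-H(b_0^2,a_t)|\le C\eps_1|A-a_t| .$$
So $w=(h-H(b_0^2,a_t))1_{B_t(y)}$ has mean square norm at most $C\eps_1(X(t)+(t/r)^\beta)$ on $B_t(y)$. The function $A-\mathcal Bw$ is holomorphic in $B_t(y)$. Hence, for $\vartheta\le\frac12$,
$$X(\vartheta t)\le C\vartheta X(t)+C\eps_1\vartheta^{-1}\big(X(t)+(t/r)^\beta\big).$$
Choose $\vartheta$ with $C\vartheta\le\vartheta^\beta/4$, and then choose $\eps_1$ small. By induction on $j$ we obtain $X(\vartheta^jr)\le C'\eps_1\vartheta^{j\beta}$ and $|a_{\vartheta^jr}-1|\le C''\eps_1\le\frac12$. Here $C'$ and $C''$ depend only on $\beta$. Thus $|A(y)|\ge\frac12$, while $|b_0|\le\frac14$.
\end{proof}

\subsection{Cutting off $g$}
Let $B_{2\sigma}(x)$ be compactly contained in $B_3$, and put $E=\int_{B_{2\sigma}(x)}|\nabla g|^2$. By the maximal inequality in the radial variable, there is a radius $s\in(\sigma,\frac32\sigma)$ with the following properties. The circle $\partial B_s(x)$ avoids $Z$, the trace of $g$ on it is in $W^{1,2}$, and
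\begin{equation}\label{good}
\begin{gathered}
\int_{\{||z-x|-s|<t\}}|\nabla g|^2\le\frac{CEt}\sigma\qquad\text{for }t\le\frac\sigma2,\\
\fint_{\partial B_s(x)}\big(\sigma^2|\nabla g|^2+g^2\big)\le C\Big(E+\fint_{B_{2\sigma}(x)}g^2\Big).
\end{gathered}
\end{equation}

Choose such a radius $s_0$ for $x=0$ and $\sigma=1$. From now on we let
$$\gamma=g\ \text{ on }B_{s_0},\qquad\gamma(z)=g\Big(\frac{s_0z}{|z|}\Big)\max\Big(2-\frac{|z|}{s_0},0\Big)\ \text{ outside }B_{s_0}.$$
Then $\gamma\in W^{1,2}(\C)$. Let $x_1,\dots,x_J$ be the points of $Z$ in $B_{s_0}$. For small $\sigma$, choose radii $s_j\in(\sigma,\frac32\sigma)$ around $x_j$ as in \eqref{good}. Define $\gamma_\sigma$ by replacing $\gamma$ in each $B_{s_j}(x_j)$ with the $1$-homogeneous extension of its boundary values. For $\eps\ll\sigma$ put $\gamma_{\sigma,\eps}=\gamma_\sigma*\omega_\eps$ and
$$\Omega_\sigma=B_{s_0}\setminus\bigcup_j\bar B_{s_j}(x_j),\qquad\Omega_{\sigma,\eps}=\{x:\bar B_\eps(x)\subset\Omega_\sigma\}.$$
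The functions $\gamma_{\sigma,\eps}$ are Lipschitz and converge to $\gamma$ in $L^2$ as $\sigma,\eps\to0$. For small $\sigma$ they satisfy the following two estimates.
\begin{enumerate}
\item[(a)] With a universal constant $C$, we have $\|\gamma_{\sigma,\eps}\|_2\le C$, and
$$\int_{B_t(y)}|\nabla\gamma_{\sigma,\eps}|^2\le Ct\qquad\text{for }|y|\ge s_0-\eps,\ t\le1 .$$
\item[(b)] With a constant $C'$ independent of $\sigma$ and $\eps$, we have, for $|y-x_j|\le s_j+\eps$ and small $t$,
$$\int_{B_t(y)}|\nabla\gamma_{\sigma,\eps}|^2\le C't^{2\beta},\qquad\text{and}\qquad\fint_{B_t(y)}\gamma_{\sigma,\eps}^2\le C't^{2\beta}\ \text{ if }t\ge\sigma .$$
\end{enumerate}

To see this, consider first $\eps=0$. Then (a) follows from \eqref{good}, because by \eqref{decay} the changes near the points $x_j$ contribute only $O(\sigma^{2\beta})$. For $t\ge\sigma/2$, (b) follows from \eqref{decay} and \eqref{good}. For $t\le\sigma/2$ they give the bound $C'\sigma^{2\beta}t/\sigma\le C't^{2\beta}$. Mollification preserves these bounds for $t\ge\eps$. For $t<\eps$ we use that $|\nabla\gamma_{\sigma,\eps}|^2$ is bounded on $B_\eps(y)$ by $C\eps^{-2}\int_{B_{2\eps}(y)}|\nabla\gamma_\sigma|^2$.

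By (a), the first estimate in \eqref{L2}, and Lemma \ref{epsreg} with $\beta=\frac12$ and $r=a=1$, there is a \emph{universal} $R_0>0$ such that
\begin{equation}\label{quarter}
|\tau|\gamma_{\sigma,\eps}^2\le\tfrac14\big|A[\gamma_{\sigma,\eps},\tau]\big|^2
\end{equation}
holds on $\{|y|\ge s_0-\eps\}$ for all $|\tau|\le R_0$. We will not need to change $R_0$ again.

\subsection{Main Lemma}

\begin{lem}\label{mainlem}
Fix $\sigma$ and $R\le R_0$. Suppose that \eqref{quarter} holds outside $\Omega_{\sigma,\eps}$ for all $|\tau|\le R$ and all small $\eps$. Then, for all $|\tau|\le R$ and all small $\eps$,
$$|\tau|\gamma_{\sigma,\eps}^2\le k\big|A[\gamma_{\sigma,\eps},\tau]\big|^2\qquad\text{on }\C .$$
\end{lem}

\begin{proof}
Let $V$ be the closure of $\Omega_{\sigma,\eps}$. By Corollary \ref{zeros}, $g\ge c>0$ on $\Omega_\sigma$. On $V$ the function $\gamma_{\sigma,\eps}$ equals $g_\eps=g*\omega_\eps$. Put $\varphi_\eps=(\psi*\omega_\eps)/g_\eps$, so that $|\varphi_\eps|\le|\zeta|$.

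We use Lemma \ref{average} with $r=k'$ and $U=B_\eps(x)$. The function $e_\eps(x)=e(B_\eps(x))$ tends to $0$ uniformly on $V$, and $\int_Ve_\eps^2\le C\eps^2$. For $x\in V$ and $|\zeta|\le k'$, the lemma gives
\begin{equation}\label{almost}
\Big|L_+\varphi_\eps+2\zeta\,\frac{L_-g_\eps}{g_\eps}\,\partial_\zeta\varphi_\eps\Big|\le\frac{Ce_\eps^2}\eps .
\end{equation}
Here and below in this proof, the constants and the terms $o(1)$ may depend on $u$ and $\sigma$. They do not depend on $\tau$.

Fix $\tau\neq0$ with $|\tau|\le R$. For $t\in[0,1]$ consider
$$\zeta_t=\frac{t\tau g_\eps^2}{A[\gamma_{\sigma,\eps},t\tau]^2}.$$
This is a continuous map from $V\times[0,1]$ to $\C\cup\{\infty\}$, and $\zeta_0=0$. Suppose that $|\zeta_t|\le k'$ on $V$ for all $t\le T$. We claim that then $|\zeta_T|\le k$, provided that $\eps$ is small. Since $k<k'$, the lemma follows from this claim by continuity.

For $t\le T$ put $\Phi(x)=\varphi_\eps(x,\zeta_t(x))$. By \eqref{char} and \eqref{almost},
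$$\db\Phi+\zeta_t\,\partial\Phi=F,\qquad\|F\|_\infty=o(1)\,\eps^{-1},\qquad\|F\|_1\le C\eps .$$
Hence $\|F\|_q=o(1)\,\eps^{2/q-1}$ for $q=p,p'$. Extend $F$ and $\zeta_t$ by zero, and put $f=(1+\zeta_t\mathcal B)^{-1}F$. Then $f$ satisfies the same $L^q$ bounds as $F$. The function $w=\mathcal Cf$ solves $\db w+\zeta_t\,\partial w=F$. Splitting the Cauchy integral at distance $\eps$, we get
$$|w|\le C\big(\eps^{1-2/p}\|f\|_p+\eps^{1-2/p'}\|f\|_{p'}\big)=o(1).$$
The difference $\Phi-w$ solves a homogeneous Beltrami equation, so it obeys the maximum principle. On $\partial\Omega_{\sigma,\eps}$ we have $|\Phi|\le|\zeta_t|\le\frac14$. Therefore $|\Phi|\le\frac12$ on $V$ for small $\eps$.

Now fix $x\in V$. The path $t\mapsto\zeta_t(x)$, $t\in[0,T]$, starts at $0$, and $|\varphi_\eps(x,\cdot)|\le\frac12$ along it. By Lemma \ref{average}, some Blaschke product of degree at most $m$ has modulus at most $\frac34$ along this path. Lemma \ref{blaschke} gives $|\zeta_T(x)|\le\kappa(\frac34)=k$.
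\end{proof}

\subsection{The uniform bound}
Write $A_\tau=A[\gamma,\tau]$. Let $\mathcal R$ be the set of all $R\in[0,R_0]$ such that $|\tau|\gamma^2\le k|A_\tau|^2$ almost everywhere, for each $|\tau|\le R$. By \eqref{L2}, $\mathcal R$ is a closed interval containing $0$.

\begin{lem}\label{schwarz}
Let $0<R\in\mathcal R$. For almost all $x$ with $\gamma(x)>0$, the function $\zeta(x,\tau)=\tau\gamma(x)^2/A_\tau(x)^2$ is holomorphic on $\{|\tau|<R\}$, for a suitable choice of representatives. Moreover, $\gamma^2\le1/R$ almost everywhere.
\end{lem}

\begin{proof}
For $0<|\tau|\le R$ we have $h_\tau=\tau\gamma^2/A_\tau$, where such quotients are read as $0$ on $\{\gamma=0\}$. Hence
$$(1+\nu\mathcal B)\,\frac{h_\tau-h_{\tilde\tau}}{\tau-\tilde\tau}=\frac{\gamma^2}{A_\tau},\qquad\nu=\frac{\tilde\tau\gamma^2}{A_\tau A_{\tilde\tau}} .$$
As $\tilde\tau\to\tau$, the coefficient $\nu$ converges in measure and eventually satisfies $|\nu|\le k'$. So the difference quotients converge in $L^2$. Together with continuity at $0$, this shows that $\tau\mapsto A_\tau-1$ is a holomorphic map into $L^2$. For almost all $x$, its power series converges at $x$ on $\{|\tau|<R\}$.

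The resulting function $\zeta(x,\cdot)$ is bounded by $k$, vanishes at $0$, and has derivative $\gamma(x)^2$ there. Now apply the Schwarz lemma.
\end{proof}

\begin{lem}\label{atzeros}
Let $R\in\mathcal R$, $|\tau|\le R$ and $1\le j\le J$. Then there is $a\ne0$ such that $\fint_{B_r(x_j)}|A_\tau-a|^2\to0$ as $r\to0$.
\end{lem}

\begin{proof}
We may assume $R>0$. For $|\tau|<R$ put $\Phi_\tau(x)=\varphi(x,\zeta(x,\tau))$. By \eqref{phieq} and \eqref{char}, it is a $W^{1,2}_{loc}$ solution of $\db\Phi_\tau+\zeta\,\partial\Phi_\tau=0$ on $B_{s_0}\setminus Z$. Since $|\Phi_\tau|\le|\zeta|\le k$, it extends to $x_j$. It is H\"older continuous there, with an exponent $\alpha$ and a constant independent of $\tau$.

The function $\tau\mapsto\zeta(x,\tau)/\tau$ has no zeros, is bounded by $1/R$, and takes the value $g(x)^2$ at $0$. By \eqref{decay}, there are generic points $x\to x_j$ with $g(x)\to0$. Along these points $\zeta(x,\tau)\to0$, by Harnack's inequality. Hence $\Phi_\tau(x_j)=0$ for all $|\tau|<R$.

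Thus, for almost all $x$ near $x_j$, the function $\varphi(x,\cdot)$ is bounded by $C|x-x_j|^\alpha$ on the connected set $\{\zeta(x,\tau):|\tau|<R\}$. Lemma \ref{blaschke} yields
$$|\tau|g(x)^2\le C|x-x_j|^{\alpha/m}\,|A_\tau(x)|^2 .$$
By \eqref{L2}, this also holds for $|\tau|=R$.

So the Beltrami coefficient $\nu$ of $S=z+\mathcal Ch_\tau$ is $O(|x-x_j|^{\alpha/m})$. By Subsection \ref{beltrami}, $S$ has a complex derivative $a\ne0$ at $x_j$. The function $w=S-S(x_j)-a(z-x_j)$ is $o(|z-x_j|)$ and solves $\db w=\nu\,\partial w+a\nu$. The Caccioppoli inequality for this equation gives $\fint_{B_r(x_j)}|\partial w|^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $R=\max\mathcal R$ and suppose that $R<R_0$. Fix $j$ and $\tau_1$ with $|\tau_1|\le R$, and take $a$ from Lemma \ref{atzeros}. Choose $r$ so small that both $C'R_0r^{2\beta}$ and $\fint_{B_{2r}(x_j)}|A_{\tau_1}-a|^2$ are less than $\eps_1^2|a|^2/100$.

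Let $\tau$ be close to $\tau_1$, and let $\sigma,\eps$ be small. By (b) and \eqref{L2}, Lemma \ref{epsreg} then applies to $A[\gamma_{\sigma,\eps},\tau]$ at all $y$ with $|y-x_j|\le s_j+\eps$. So \eqref{quarter} holds at these points.

Cover the disc $\{|\tau_1|\le R\}$ by finitely many such neighbourhoods, for each $j$. We obtain $R'\in(R,R_0]$ such that the assumption of Lemma \ref{mainlem} holds with $R'$, for all small $\sigma$. Let $\eps\to0$ and then $\sigma\to0$ in its conclusion, using \eqref{L2}. This shows that $R'\in\mathcal R$, a contradiction.

Hence $R_0\in\mathcal R$. By Lemma \ref{schwarz}, $g^2\le1/R_0$ on $B_1$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Countably many components}

\begin{lem}\label{replace}
Let $B=B_{3r}(x)$ and let $u_1,u_2,\ldots\in W^{1,2}(B)$ satisfy $|\nabla u_i|\le g\in L^2(B)$. Then there are $v_i\in u_i+W^{1,2}_0(B)$ and $\hat g\in L^2(B)$ such that $|\nabla v_i|\le\hat g$, $\int_B\hat g^2\le\int_Bg^2$, and
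\begin{equation}\label{estimate}
\esup_{B_r(x)}\hat g^2+\int_{B_{2r}(x)}|\nabla\hat g|^2\le\frac C{r^2}\int_Bg^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $(v_1^m,\dots,v_m^m)$ minimize $\int_Bg_m^2$, where $g_m=\max_i|\nabla v_i^m|$, with the boundary values of $(u_1,\dots,u_m)$. Then $\int g_m^2\le\int g^2$, and $g_m$ satisfies \eqref{estimate} by Theorem \ref{finite} and scaling. Along a subsequence, $g_m$ converges weakly in $L^2$ and each $v_i^m$ converges weakly in $W^{1,2}$. All the inequalities are convex, so they hold for the limits.
\end{proof}

\subsection{Energy minimizers}

\begin{proof}[Proof of Theorem \ref{main}]
The map $u$ takes almost all its values in a separable set $Y\subset X$. Distance functions from a countable dense subset give an isometric embedding $\iota:Y\to\ell^\infty$. Let $u_i$ be the coordinates of $\iota\circ u$, so that $g_u=\sup_i|\nabla u_i|$. Apply Lemma \ref{replace} on $B=B_{3r}(x)$ with $g=g_u$. Put $w_i=\frac12(u_i+v_i)$ on $B$, and $w_i=u_i$ elsewhere.

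All $|\nabla w_i|$ are bounded by a single $L^2$ function, equal to $\frac12(g_u+\hat g)$ on $B$ and to $g_u$ elsewhere. By the pointwise maximal function estimate for Sobolev functions, $w=(w_i)$ is an essentially separably valued map to $\ell^\infty$. Its generalized gradient is bounded by the same function.

Since $X$ is injective, $\iota^{-1}$ extends to a $1$-Lipschitz map $\pi:\ell^\infty\to X$. The map $\pi\circ w$ agrees with $u$ outside $B$. Therefore
$$\int_Bg_u^2\le\int_B\Big(\frac{g_u+\hat g}2\Big)^2\le\int_Bg_u^2-\frac14\int_B(g_u-\hat g)^2 .$$
Hence $g_u=\hat g$ on $B$, and \eqref{estimate} is the required estimate. A map with locally bounded generalized gradient has a locally Lipschitz representative.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plateau}]
Every Sobolev disc $v$ satisfies $E_+^2(v)\ge\Area_{\mu^i}(v)$. Equality holds if the energy of $v$ cannot be decreased by a biLipschitz reparametrization (\cite{LW2}, Corollary 3.3 and Lemma 4.1). Thus equality holds for $u$.

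If $X$ is not injective, embed it isometrically into an injective space. In both cases $u$ has least area among the discs spanning $\Gamma$ in an injective space. Every such disc $v$ satisfies
$$E_+^2(v)\ge\Area_{\mu^i}(v)\ge\Area_{\mu^i}(u)=E_+^2(u).$$
So Theorem \ref{main} applies.
\end{proof}

\subsection{Extremal metrics}

\begin{proof}[Proof of Theorem \ref{extremal}]
Let $\mathcal A$ be the closure in $L^2(M)$ of the convex set of admissible functions of finite area. Let $\rho$ be its unique element of least norm.

We need a smoothing operator. Choose vector fields $V_1,\dots,V_N$ which span all tangent spaces. For $t\in\R^N$, let $F_t$ be the composition of their flows for the times $t_1,\dots,t_N$. Let $T_\eps f$ be the average of $(f\circ F_t)\,\|dF_t\|$ against a smooth probability density supported in $\{|t|<\eps\}$. Then $T_\eps$ preserves admissibility and maps $L^2$ continuously to $C^0$. Moreover, $T_\eps f\to f$ in $L^2$, and the norms of $T_\eps$ on $L^\infty$ are uniformly bounded. In particular, $T_\eps\rho$ is admissible. Adding small constants, we find continuous, positive, admissible functions $\rho_n\to\rho$.

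Let $B=B_{3r}(x)$ be a disc whose closure lies in a holomorphic chart. We express all densities in this chart. Let $d_n$ be the length metric defined by $\rho_n$ on $\bar B$. Put $u_i=d_n(y_i,\cdot)$, where $(y_i)$ is dense in $\partial B$. Apply Lemma \ref{replace} with $g=\rho_n$, and let $\rho_n'$ equal $\hat g$ on $B$ and $\rho_n$ elsewhere.

Extend $v_i-u_i$ by zero. By Fuglede's lemma \cite{HKST}, outside a family of loops of $2$-modulus zero, suitable representatives of all $v_i-u_i$ are absolutely continuous along the loop, and $\hat g$ is an upper gradient of all $v_i$ along its parts in $B$. Let $c$ be a non-contractible loop outside this family. Each arc of $c$ in $B$ with endpoints $y,y'\in\partial B$ has $\rho_n'$-length at least
$$\sup_i|u_i(y)-u_i(y')|=d_n(y,y').$$
Replacing these arcs by $d_n$-geodesics gives a homotopic loop. Hence $\int_c\rho_n'\ge\ell(c)$.

There is a function $f\ge0$ in $L^2$ with infinite integral along all exceptional loops. Then $\rho_n'+tf$ is admissible for all $t>0$, so $\rho_n'\in\mathcal A$. Since $\|\rho_n'\|_2\le\|\rho_n\|_2$, the parallelogram law gives $\rho_n'\to\rho$. By \eqref{estimate}, $\rho$ is essentially bounded and in $W^{1,2}$ on $B_r(x)$, and hence on $M$.

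Finally, choose $\eps_j\to0$ such that $T_{\eps_j}\rho\to\rho$ almost everywhere. These functions are admissible and uniformly bounded. By Fatou's lemma, $\limsup_jT_{\eps_j}\rho$ is a bounded admissible representative of $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{systole}]
For a conformal structure $M$, let $\mathfrak a(M)$ be the least area in Theorem \ref{extremal} for $\ell\equiv1$. By the smoothing above, it equals the infimum over smooth metrics in the conformal class. A $K$-quasiconformal diffeomorphism changes $\mathfrak a$ by at most the factor $K$. So $\mathfrak a$ is continuous on the moduli space.

If $M$ contains a non-contractible annulus of modulus $\mu$, then $\mathfrak a(M)\ge\mu$ by the length--area inequality. By Mumford's compactness theorem \cite{Mum} and the collar lemma, $\mathfrak a$ is therefore proper; for tori this is elementary. Hence $\mathfrak a$ attains its minimum. Apply Theorem \ref{extremal} to a minimizing conformal structure.
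\end{proof}

\end{document}
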